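# Hierarchically hyperbolic groups are asymptotically CAT(0) and satisfy the Farrell–Jones Conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every hierarchically hyperbolic group has an invariant asymptotically CAT(0) metric, admits a $\mathcal Z$-structure, and satisfies the Farrell–Jones Conjecture in $K$- and $L$-theory. Durham, Minsky and Sisto proved the first two statements for colorable groups, and the third under a further hypothesis on stabilizers of domains.

The metric comes from an $\ell^2$ version of the distance formula. The other two results hold for every group acting properly and coboundedly on an injective space, which need not be locally compact or finite-dimensional.

## 1. Introduction

Hierarchically hyperbolic groups (HHGs) and spaces (HHSs) [BHS19] give a common framework for hyperbolic groups, mapping class groups and many cubical groups. Durham–Minsky–Sisto [DMS] showed that an HHG is asymptotically CAT(0), in a sense adapted from Kar [Kar], provided that it is *colorable*. This means that the domains split into finitely many pairwise transverse families which the group permutes. Colorability can fail [Ha], and our first theorem removes it.

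**Theorem 1.** *Every HHS admits an asymptotically CAT(0) metric which is invariant under automorphisms and quasi-isometric to the original metric via the identity. In particular, every HHG $G$ has a $G$-invariant asymptotically CAT(0) metric quasi-isometric to its word metrics.*

The same hypothesis is used in [DMS] to build $\mathcal Z$-structures in the sense of Bestvina [Be] and Dranishnikov [Dr]. It is unnecessary there as well.

**Theorem 2.** *Every HHG admits a $\mathcal Z$-structure in which the action extends to the boundary.*

Bartels–Bestvina [BB] proved the Farrell–Jones Conjecture for mapping class groups. In [DMS] it is proved for colorable HHGs in which the stabilizers of non-maximal domains already satisfy it. We prove it without either assumption. Throughout, the conjecture is meant in both $K$- and $L$-theory, with coefficients in additive categories and with finite wreath products.

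**Theorem 3.** *Every HHG satisfies the Farrell–Jones Conjecture.*

By surgery theory (see the introduction of [BL]), this gives:

**Corollary 4.** *A closed aspherical manifold of dimension at least $5$ whose fundamental group embeds in an HHG is topologically rigid.*

### 1.1. An $\ell^2$ distance formula

Up to an additive constant, our metric is
$$d_2(x,y)=\sup\Big\{\sum_U w_U\,a_U(x,y)\ :\ \sum_{U\in A}w_U^2\le1\text{ for each pairwise orthogonal family }A\Big\},$$
where $a_U$ is a smoothed and truncated distance in the hyperbolic space $\mathcal C(U)$. Colorability enters [DMS] through the exactly stable projections of [BBFS]. We use instead a smoothing, available in any HHS, whose errors are summable over all domains.

There is one respect in which we obtain less than [DMS]. Our error in the CAT(0) inequality is $O(t^{1-1/(4\xi+8)})$, where $\xi$ is the complexity, whereas they obtain $O(\sqrt t)$ in the colorable case. We do not know whether $O(\sqrt t)$ holds in general.

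### 1.2. Spaces with conical midpoints

A metric space has *conical midpoints* if it has a symmetric map $\operatorname{mid}$, assigning a midpoint to each pair of points, such that
$$d(\operatorname{mid}(x,y),\operatorname{mid}(x',y'))\le\tfrac12d(x,x')+\tfrac12d(y,y').$$
CAT(0) spaces and injective spaces have conical midpoints preserved by all isometries [La, Proposition 3.8]. Haettel–Hoda–Petyt [HHP] proved that every HHG acts metrically properly and coboundedly on an injective space. Hence Theorems 2 and 3 are special cases of the following.

**Theorem 5.** *Let $G$ act metrically properly and coboundedly by isometries on a space with $G$-equivariant conical midpoints. Then $G$ satisfies the Farrell–Jones Conjecture, and admits a $\mathcal Z$-structure in which the action extends to the boundary.*

The closest earlier results are those of Bartels–Lück [BL], Wegner [We] and Kasprowski–Rüping [KR1] on the conjecture, and of Danielski [Da] on boundaries. They concern proper, finite-dimensional spaces, and so do not apply to the spaces of [HHP].

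We replace the balls used for the transfer in [BL] by spaces of probability measures, and we build long covers using the Breuillard–Green–Tao theorem. Our transfer spaces have unbounded dimension. Bunke–Kasprowski–Winges [BKW] allow this in $K$-theory, and we show that it is also harmless in $L$-theory.

### 1.3. Outline of the paper

Section 2 states the main technical result on HHSs, Theorem 2.1, and Section 3 deduces Theorem 1 from it. Sections 4–6 prove Theorem 5 and use no hierarchical geometry. Sections 7–9 prove Theorem 2.1.

## 2. Preliminaries and statement of the four-point theorem

### 2.1. Background on HHSs

Fix an HHS $(\mathcal X,\mathfrak S)$ of complexity $\xi$. An automorphism is an isometry of $\mathcal X$, together with a relation-preserving permutation $g$ of $\mathfrak S$ and isometries $\mathcal C(U)\to\mathcal C(gU)$ intertwining all projections.

We say that $\rho^V_U$ *is defined* if $V\sqsubsetneq U$ or $V\pitchfork U$. We treat the bounded sets $\pi_U(x)$ and $\rho^V_U$ as points, using Hausdorff distance $d_U$, and abbreviate them to $x$ and $V$. The Gromov product in $\mathcal C(U)$ is written $(p|q)^U_s$. A point $m$ is *$B$-between* $x$ and $y$ if $(x|y)^U_m\le B$ for all $U$.

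For a large enough $E\geq1$ the following hold, by [BHS19] and, for (H4), [DHS, Lemma 1.5].

- **(H1)** $(p|q)^U_s\ge\min\{(p|t)^U_s,(t|q)^U_s\}-E$.
- **(H2)** If $U\pitchfork V$, then $\min\{d_U(x,V),d_V(x,U)\}\le E$.
- **(H3)** If $\rho^V_U$ is defined and $(x|y)^U_V>E$, then $d_V(x,y)\le E$.
- **(H4)** If $V,V'$ are nested or orthogonal and $\rho^V_U,\rho^{V'}_U$ are defined, then $d_U(V,V')\le E$.
- **(H5)** A pairwise non-transverse family has at most $E$ elements.
- **(H6)** The domains $V\sqsubsetneq W$ with $d_V(x,y)>E$ are all nested in members of a family of at most $Ed_W(x,y)+E$ domains properly nested in $W$.
- **(H7)** For any threshold $K\ge E$, the sum of those $d_U(x,y)$ exceeding $K$ equals $d(x,y)$ up to additive and multiplicative error.
- **(H8)** Any $x,y$ are joined by a *hierarchy path*: a sequence of points $E$-between them, with consecutive points $E$-close in every $\mathcal C(U)$. Any three points have a *median*, which is $E$-between each two of them.
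- **(H9)** If $U\perp V$ and $x,y\in\mathcal X$, then some $z$ has $d_U(z,x)\le E$ and $d_V(z,y)\le E$.

We will also use the realization theorem [BHS19, Theorem 3.1]. Note that if $U\pitchfork V$ and $d_U(x,y),d_V(x,y)>2E$, then (H2) gives, after possibly swapping $x$ and $y$,
$$d_U(x,V)\le E\quad\text{and}\quad d_V(y,U)\le E.\tag{2.1}$$
In Sections 3 and 7–9, implied constants depend only on the HHS.

### 2.2. The four-point theorem

Set $\theta=1-1/(\xi+2)$.

**Theorem 2.1.** *There are constants $B,C$ and an automorphism-invariant metric $d_2$ on $\mathcal X$, quasi-isometric to $d$ via the identity, with the following properties.*

1. *Any $x,y$ are joined by a $(1,C)$-quasi-geodesic $\gamma:[0,d_2(x,y)]\to\mathcal X$ such that $\gamma(t)$ is $B$-between $\gamma(s)$ and $\gamma(u)$ whenever $s\le t\le u$.*
2. *Let $m$ be $B$-between $x$ and $y$, let $z\in\mathcal X$, and put $e=C(1+\min\{d_2(x,y),d_2(z,m)\})^\theta$. Then there are points $\hat x,\hat y,\hat z,\hat m$ in a CAT(0) space with*
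$$d(\hat x,\hat y)\ge d_2(x,y)-e,\qquad d(\hat z,\hat m)\ge d_2(z,m)-e,$$
*and $d(\hat u,\hat v)\le d_2(u,v)+e$ for the other four pairs.*

It matters that the error in (2) depends only on the shorter diagonal.

## 3. Asymptotically CAT(0) metrics from four-point models

In this section we deduce Theorem 1. We use the definition from [DMS], omitting an immaterial shift of $\delta$ by $C$.

If $p$ lies on a $(1,C)$-quasi-geodesic from $x$ to $y$, put $\delta(p)=\min\{d(x,p),d(p,y)\}$. A *comparison point* for $p$ is a point $\bar p$ on the side $[\bar x,\bar y]$ of a Euclidean comparison triangle with $|d(\bar x,\bar p)-d(x,p)|\le C$.

**Definition 3.1.** A metric space is *asymptotically CAT(0)* if there are $C$ and a sublinear non-decreasing function $\kappa$ such that any two points are joined by a $(1,C)$-quasi-geodesic, and any points $p,q$ on a triangle of $(1,C)$-quasi-geodesics satisfy
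$$d(p,q)\le d(\bar p,\bar q)+\kappa(\delta(p))+\kappa(\delta(q)).$$

We first treat the case where one of the points is a vertex. Put $\theta'=(1+\theta)/2$.

**Lemma 3.2.** *Let $\gamma$ be as in Theorem 2.1(1), and let $\ell=d_2(x,y)$, $p=\gamma(\lambda\ell)$ and $\delta=1+\min\{\lambda,1-\lambda\}\ell$. For every $z$,*
$$d_2(z,p)^2\le(1-\lambda)d_2(z,x)^2+\lambda d_2(z,y)^2-\lambda(1-\lambda)\ell^2+O\big(\delta^{\theta'}(d_2(z,p)+\delta)\big).$$

*Proof.* Let $\phi(t)=d_2(z,\gamma(t))$. Let $f(t)$ be $\phi(t)^2-t^2$ minus the affine function which makes $f(0)=f(\ell)=0$. We have to bound $f(\lambda\ell)$ from above.

Suppose that $s<t<u$ and $t=(1-\nu)s+\nu u$, and that $T\ge1$ satisfies $t-s\le T$ and $\min\{\phi(t),u-s\}=O(T)$. We claim that
$$f(t)\le(1-\nu)f(s)+\nu f(u)+O\big(T^{\theta'}(\phi(t)+T)\big).\tag{3.1}$$
Apply Theorem 2.1(2) to $\gamma(s),\gamma(u),z$ and $m=\gamma(t)$, so that $e=O(T^\theta)$. Let $\hat n$ lie a fraction $\nu$ along the geodesic between the first two model points. Since $\nu(1-\nu)(u-s)\le T$, the CAT(0) inequality gives $d(\hat m,\hat n)^2=O(eT)$ and
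$$d(\hat z,\hat n)^2\le(1-\nu)\phi(s)^2+\nu\phi(u)^2-(t-s)(u-t)+O\big(e(\phi(t)+T)\big).$$
The first estimate gives $\phi(t)\le d(\hat z,\hat n)+O(T^{\theta'})$, and (3.1) follows.

By symmetry we assume $t=\lambda\ell\le\ell/2$. If $t<1$, the triangle inequality suffices. Otherwise put $D=\phi(t)+t$ and $t_k=2^kt$, and let $k_0$ be the first $k$ with $t_k>\min\{D,\ell/2\}$. Then $t_k$ and $\phi(t_k)$ are $O(D)$ for $k\le k_0$.

For $k<k_0$, (3.1) applied to $(0,t_k,t_{k+1})$ gives $f(t_k)\le\frac12f(t_{k+1})+O(t_k^{\theta'}D)$. Applied to $(0,t_{k_0},\ell)$, it gives $f(t_{k_0})\le O(t_{k_0}^{\theta'}D)$. Therefore $f(t)\le O\big(D\sum_k2^{-k}t_k^{\theta'}\big)=O(t^{\theta'}D)$. ∎

*Proof of Theorem 1.* Let $p,q$ be as in Definition 3.1, and put $\delta=1+\max\{\delta(p),\delta(q)\}$ and $\theta''=(1+\theta')/2=1-1/(4\xi+8)$. Join the vertices by paths from Theorem 2.1(1). Lemma 3.2, with $z=p$, shows that $p$ is $O(\delta^{\theta''})$-close to the point of these paths corresponding to $\bar p$. The same holds for $q$, so we may replace $p,q$ by these points.

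Say $q$ lies a fraction $\nu$ along the side from $u$ to $v$. Use Lemma 3.2 to bound $d_2(p,q)^2$ in terms of $d_2(p,u)^2$ and $d_2(p,v)^2$, and then again to bound these two. The main terms are identities in the Euclidean plane. Since $(1-\nu)d_2(p,u)+\nu d_2(p,v)\le d_2(p,q)+O(\delta)$, we get
$$d_2(p,q)^2\le d(\bar p,\bar q)^2+O\big(\delta^{\theta'}(d_2(p,q)+\delta)\big).$$
Hence $d_2(p,q)\le d(\bar p,\bar q)+O(\delta^{\theta''})$. ∎

## 4. A boundary and a $\mathcal Z$-structure

### 4.1. Standing assumptions

In Sections 4–6, $G$ acts on a space $M$ as in Theorem 5. We first improve the midpoints to geodesics, following Descombes–Lang [DL] and Basso [Bas].

**Lemma 4.1.** *After replacing $M$ by an ultrapower of its completion, any $x,y$ are joined by a unit speed geodesic $c_{x,y}$ so that the following hold. The family is closed under $G$, reversal and subsegments. The functions $d(c_{x,y}(t),c_{x',y'}(t))$ and $d(c_{x,y}(t),x')$ are convex in $t$ where defined.*

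*Proof.* Call a sequence *taut* if $x_i=\operatorname{mid}(x_{i-1},x_{i+1})$ at every interior index. The distance between two taut sequences is a convex function of the index.

The completion of $M$ is geodesic. In it, consider the sequences $x=x_0,\dots,x_n=y$ with steps at most $d(x,y)/n$. Replacing each interior $x_i$ by $\operatorname{mid}(x_{i-1},x_{i+1})$ preserves this set and strictly contracts the complete metric $\max_i d(x_i,x_i')/(i(n-i))$. So one of these sequences is taut.

In the ultrapower, take all unit speed geodesics which at interior times have the form $t\mapsto\lim_\omega x^j_{\lfloor jt\rfloor}$, where $x^j$ is taut with steps $O(1/j)$. These join any two points and have the required closure and convexity properties. By convexity they are determined by their endpoints. ∎

The action is still proper and cobounded, and $G$ is finitely generated. Fix $o\in M$ and $r\geq1$ such that the open $r$-balls about $Go$ cover $M$. Write $|x|=d(o,x)$ and $|g|=|go|$.

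We extend $c_{x,y}$ to be constant after it reaches $y$. If $\ell=\min\{d(x,y),d(x',y')\}$, then convexity gives
$$d(c_{x,y}(t),c_{x',y'}(t))\le d(x,x')+2\min\{1,t/\ell\}\,d(y,y').\tag{4.1}$$

### 4.2. The boundary

Let $\partial M$ be the set of rays from $o$ whose initial segments belong to our family. Identifying $y$ with $c_{o,y}$, give $\overline M=M\cup\partial M$ the metrizable topology of locally uniform convergence. By (4.1), two sequences at bounded distance have the same limits in $\partial M$.

**Lemma 4.2.** *The map $(x,y,t)\mapsto c_{x,y}(t)$ extends continuously to $y\in\overline M$, and the action of $G$ extends to $\overline M$. Every sequence tending to infinity subconverges, and $\partial M$ is compact and finite-dimensional.*

*Proof.* Put $y_T=c_{o,y}(T)$. By (4.1), $c_{x,y}(T)$ is within $|x|$ of $y_T$, and so $d(c_{x,y}(t),c_{x,y_T}(t))\le2t|x|/(T-|x|)$ for large $T$. Thus the map is a limit of maps defined on $\overline M$, uniformly in $y$. This gives both extensions.

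Given a sequence in $\overline M$ tending to infinity, pass to a subsequence such that, for each integer $T$, the points $y_T$ eventually lie in one $r$-ball about an orbit point. By (4.1) and completeness, this subsequence converges.

Finally, as in [Sw], the sets $\{\zeta\in\partial M:d(\zeta(T),go)<r\}$ form open covers of bounded multiplicity whose mesh tends to $0$ as $T\to\infty$. ∎

### 4.3. The $\mathcal Z$-structure

A $\mathcal Z$-structure is a compact Euclidean retract (ER) $\overline P$ with a $\mathcal Z$-set $Z$ such that $G$ acts properly and cocompactly on $\overline P-Z$, and translates of compact sets form null families.

We use the following criterion [BM, Proposition 2.1]. Let $\overline P$ be a finite-dimensional compactum, and let $Z$ be closed with empty interior and ANR complement. Suppose that each neighborhood $U$ of a point of $Z$ contains a neighborhood $V$ of that point such that spheres in $V-Z$ contract in $U-Z$. Then $\overline P$ is an ANR and $Z$ is a $\mathcal Z$-set.

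**Theorem 4.3.** *$G$ has a $\mathcal Z$-structure with boundary $\partial M$, to which the action extends.*

*Proof.* Let $P$ be the nerve of the cover by the balls $B(go,r)$. It is locally finite, finite-dimensional and cocompact. Balls are convex, so the nerve theorem, applied to $M$ and to its balls, shows that $P$ is contractible and uniformly contractible.

Let $i:M\to P$ come from a partition of unity, and let $j:P\to M$ extend $g\mapsto go$ by geodesic coning. Then $ji$ moves points a bounded distance, and $ij$ is boundedly homotopic to the identity.

Let $\overline P=P\cup\partial M$ be the closure of the graph of $j$ in $P^+\times\overline M$, where $P^+$ is the one-point compactification. It is a finite-dimensional compactum by Lemma 4.2 and the sum theorem. As $j$ is equivariant up to bounded error, the action extends and the null condition holds.

For $\zeta\in\partial M$, let $O_T=\{y:d(y_T,\zeta(T))<1\}$. The set $O_T\cap M$ contracts in its $1$-neighborhood: slide $y$ to $y_T$, and then to $\zeta(T)$. Hence $j^{-1}(O_T)$ contracts in the preimage of a uniformly bounded neighborhood of $O_T\cap M$. By (4.1), this preimage lies in any given neighborhood of $\zeta$ once $T$ is large. The criterion applies, and $\overline P$ is a contractible finite-dimensional ANR, hence an ER. ∎

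## 5. Long covers

Let $\mathcal F$ be the family of finitely generated virtually nilpotent subgroups of $G$. An *$N$-family* on a $G$-space is a collection of subsets $(U_i)_{i\in I}$ such that $I$ is a $G$-set with stabilizers in $\mathcal F$, $gU_i=U_{gi}$, and each point lies in $U_i$ for at most $N$ indices. For $x,y\in M$, put
$$\Omega_{w,\alpha}(x,y)=\{(v,g)\in G\times G:\ d(go,y)\le\alpha,\ d(c_{vo,y}(t),x)\le w\text{ for some }t\in[0,\alpha]\}.$$
The goal of this section is the following.

**Proposition 5.1.** *For every $w$ there is $N$ with the following property. For every $\alpha\geq1$ there are $R_0$ and an $N$-family on $G\times G$ such that $\Omega_{w,\alpha}(x,y)$ lies in a member whenever $d(x,y)\ge R_0$.*

The use of a doubling property follows [KR2, Ba]. In our case, stabilizers of pairs of boundary points can be large, and we deal with them using the following theorem.

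**Theorem 5.2** ([BGT, Corollary 1.7]). *For each $D$ there is $D'$ such that a finite nonempty subset $A$ of a group with $|A^2|\le D|A|$ is covered by $D'$ left cosets of a finitely generated virtually nilpotent subgroup.*

### 5.1. Boxes

Put $W=w+8r$ and $Z=\partial M\times\partial M$. For $h\in G$ and $z=(z_-,z_+)\in Z$, define $q=q_{h,z}:\mathbb R\to M$ by $q(\pm t)=c_{ho,z_\pm}(t)$ for $t\ge0$. Let $\Lambda\subset G\times Z$ be the invariant open set on which
$$d(c_{q(t),z_\pm}(s),q(t\pm s))<3r\quad\text{for all }|t|\le100\alpha,\ 0\le s\le100\alpha.$$
For $(h,z)\in\Lambda$, define the finite *boxes*
$$B_k(h,z)=\{h'\in G:\ d(h'o,q_{h,z}(t))\le kW\text{ for some }|t|\le k\alpha\}.$$

**Lemma 5.3.** *Let $(h,z)\in\Lambda$.*

1. *If $(h',z)\in\Lambda$, $B_j(h,z)$ meets $B_k(h',z)$, and $j+k+m\le100$, then $B_m(h',z)\subset B_{j+k+m+1}(h,z)$.*
2. *The set $\{h'\in B_{40}(h,z):(h',z)\in\Lambda\}$ splits into at most $D$ classes such that $h''\in B_1(h',z)$ whenever $h',h''$ are in the same class. Here $D$ does not depend on $\alpha$, $h$ or $z$.*

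*Proof.* Let $q,q'$ be the paths of two points of $\Lambda$ over $z$. By (4.1),
$$d(q(t+s),q'(t'+s))\le d(q(t),q'(t'))+6r\quad\text{for }|t|,|t'|,|s|\le100\alpha.\tag{5.1}$$
This gives (1).

For (2), choose for each $h'$ a time $|t'|\le40\alpha$ with $d(h'o,q_{h,z}(t'))\le40W$. By (5.1), $q_{h',z}(-t')$ is within $41W$ of $ho$. Classify $h'$ by $\lfloor t'/\alpha\rfloor$ and by an orbit point within $r$ of $q_{h',z}(-t')$. There are boundedly many classes. If $h',h''$ are in the same class, then (5.1) gives $d(q_{h',z}(t''-t'),h''o)\le8r$. ∎

### 5.2. Markers

**Lemma 5.4.** *There is $N$, independent of $\alpha$, and an $N$-family of open subsets of $G\times\overline M^2$ such that $B_1(h,z)\times\{z\}$ lies in a member for every $(h,z)\in\Lambda$.*

*Proof.* The space $Z$ is a union of $\dim Z+1$ invariant subsets of dimension at most $0$. Indeed, take a countable basis whose boundaries have smaller dimension. The union of all translates of these boundaries has smaller dimension, and its complement has dimension at most $0$, so we can induct.

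It suffices to treat one such subset $Z'$, using open subsets of $Y=G\times Z'$. Indeed, $G\times\overline M^2$ has an invariant metric, and we can extend each relatively open $V\subset Y$ to $\{p:d(p,V)<d(p,Y-V)\}$. This creates no new finite intersections.

Cover $\{z\in Z':(e,z)\in\Lambda\}$ by subsets $O_1,O_2,\dots$ which are clopen in $Z'$. We take $O_j$ to be a neighborhood of a point $z_j$, small enough that:

- $B_k(e,z)\subset B_{k+1}(e,z')$ for $z,z'\in O_j$ and $k\le20$;
- if $g\in B_{20}(e,z_j)$ and $gO_j$ meets $O_j$, then $gz_j=z_j$.

Let $A_j=\operatorname{Stab}(z_j)\cap B_{16}(e,z_j)$. By Lemma 5.3(1), $A_j^2\subset\operatorname{Stab}(z_j)\cap B_{33}(e,z_j)$. Each class of Lemma 5.3(2) meets $\operatorname{Stab}(z_j)$ in a subset of a translate of $A_j$. So $|A_j^2|\le D|A_j|$, and $A_j$ is covered by $D'$ left cosets of some $F_j\in\mathcal F$.

Define sets of *markers* $\mathcal M_j\subset Y$ inductively. We put $(h,z)$ in $\mathcal M_j$ if $h^{-1}z\in O_j$ and there is no $(h',z)\in\mathcal M_l$ with $l<j$ and $h\in h'B_2(e,z_l)$. These sets are invariant and clopen. For each $j$ and each coset $gF_j$, take the open set
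$$V_{j,gF_j}=\{(hb,z):\ (h,z)\in\mathcal M_j,\ h\in gF_j,\ b\in B_6(e,z_j)\}.$$

*Covering.* If $(h,z)\in\Lambda\cap Y$, then $h\in B_3(h',z)$ for some marker $(h',z)\in\mathcal M_l$. Hence $B_1(h,z)\subset B_5(h',z)\subset h'B_6(e,z_l)$.

*Multiplicity.* The markers $(h,z)$ contributing to a given point $(h'',z)$ have $h''\in B_7(h,z)$. So any two of them satisfy $h'\in B_{15}(h,z)$. By construction, markers with different indices lie in different classes of Lemma 5.3(2). Thus at most $D$ indices $j$ occur.

If $(h,z)$ and $(h',z)$ both have index $j$, then $h^{-1}h'$ lies in $B_{16}(e,z_j)$ and sends $h'^{-1}z\in O_j$ into $O_j$. So $h^{-1}h'\in A_j$, and at most $D'$ cosets of $F_j$ occur. The multiplicity is therefore at most $DD'$. ∎

*Proof of Proposition 5.1.* Given $T$, choose equivariantly $h(v,g)\in G$ with $d(h(v,g)o,c_{vo,go}(T))<r$. Pull back the family of Lemma 5.4 along $(v,g)\mapsto(h(v,g),(vo,go))$. We claim that this works for large $T$, with $R_0=T^2$.

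If not, take counterexamples $(x_T,y_T)$ with $T\to\infty$, and put $c_T=c_{x_T,y_T}$. After translating and passing to a subsequence, $|c_T(T)|<r$ and $(x_T,y_T)\to z\in Z$. For $q=q_{e,z}$, (4.1) gives $d(q(t),c_T(T+t))\le r+o(1)$, locally uniformly in $t$. Another application of (4.1) shows that $(e,z)\in\Lambda$. So some member of the family contains $B_1(e,z)\times O$, with $O$ a neighborhood of $z$.

Let $(v,g)\in\Omega_{w,\alpha}(x_T,y_T)$, with $t$ as in the definition. Then $(vo,go)$ is at bounded distance from $(x_T,y_T)$, so it lies in $O$ for large $T$. Since $d(x_T,y_T)\ge T^2$, (4.1) also gives $d(c_{vo,go}(T),c_T(T-t))\le w+o(1)$. Hence $d(h(v,g)o,q(-t))\le w+2r+o(1)$, and $h(v,g)\in B_1(e,z)$. These estimates are uniform in $(v,g)$, a contradiction. ∎

## 6. The Farrell–Jones Conjecture

### 6.1. A criterion without a bound on the transfer spaces

A *homotopy coherent action* on $X$ consists of continuous maps $\Gamma(g_k,t_k,\dots,t_1,g_0,x)\in X$, with $g_i\in G$ and $t_i\in[0,1]$, such that $\Gamma(e,x)=x$ and the following moves preserve the value.

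- **(a)** If $t_i=1$, replace $g_i,t_i,g_{i-1}$ by $g_ig_{i-1}$.
- **(b)** If $t_i=0$, replace $t_i,g_{i-1},\dots,x$ by $\Gamma(g_{i-1},\dots,x)$.
- **(c)** If $g_i=e$, delete it and multiply the two adjacent parameters. If only one parameter is adjacent, delete that too.

**Proposition 6.1.** *Let $\Gamma_n$ be homotopy coherent actions on compact ERs $X_n$. Let $\Sigma_n$ be $G$-simplicial complexes of dimension at most $N$ with stabilizers in $\mathcal F$, and let $f_n:X_n\to\Sigma_n$ be continuous. Suppose that for all $g_0,\dots,g_k$,*
$$\|f_n\Gamma_n(g_k,t_k,\dots,g_0,x)-g_k\cdots g_0f_n(x)\|_1\to0$$
*uniformly in the $t_i$ and $x$. Then the $K$- and $L$-theoretic assembly maps of $G$ relative to $\mathcal F$ are isomorphisms, for all coefficients.*

*Proof.* The hypothesis says that $G$ is finitely homotopy $\mathcal F$-amenable [BKW, Definition 5.4]. So the $K$-theoretic statement is the main result of [BKW, Section 5].

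For $L$-theory we follow [BL, Section 11], where $\dim X_n$ is bounded, and insert one step. Fix a coefficient category with involution. Let $\mathcal O(Z)$ be the obstruction category of [BL], relative to $\mathcal F$, over a metric $G$-space $Z$. A morphism is *$(\varepsilon,S)$-controlled* if it propagates at most $\varepsilon$ in $Z$, and by elements of the finite symmetric set $S\ni e$ in $G$. Sums and duals preserve control, and $k$-fold composites are $(k\varepsilon,S^k)$-controlled.

By a *complex* we mean a finite $0$-dimensional ultra-quadratic Poincaré complex $(C,\psi)$ over the idempotent completion of $\mathcal O(Z)$. It is controlled if its objects, differentials and $\psi$ are, as well as a homotopy inverse of $\varphi=\psi+\psi^*$ and the two homotopies. We use three results from [BL].

1. *Obstruction* (Theorem 5.2 and Section 11). It suffices to show that $L_0^{\langle-\infty\rangle}(\mathcal O(\mathrm{pt}))=0$ for all coefficients. Given the $K$-theoretic statement, each class $a$ in this group is represented by a nonsingular quadratic form.

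2. *Transfer* (Section 10). For such an $a$ there are $S$ and $\beta$ with the following property. Let $X$ be a compact ER, of any dimension, with a homotopy $S$-action, and let $P_2X$ be its space of unordered pairs. For every $\Lambda>0$, the class $a$ lifts to a $(\beta,S)$-controlled complex over $G\times P_2X$. The metric here is the largest one which is at most $\Lambda$ times that of $P_2X$ on each slice, and in which $(g,p)$ and $(gs^{-1}s',p')$ are at distance at most $1$ whenever maps representing $s,s'\in S$ in the homotopy action send $p,p'$ to the same point.

3. *Stability* (Theorem 5.3). For all $N',S'$ there is $\varepsilon(N',S')>0$ with the following property. Over a $G$-simplicial complex of dimension at most $N'$ with stabilizers in $\mathcal F$, an $(\varepsilon,S')$-controlled complex concentrated in degrees $[-N',N']$ represents zero.

The space $P_2\Sigma_n$ is a complex of dimension at most $2N$ with stabilizers in $\mathcal F$. Its $\ell^1$ metric is controlled by its quotient metric, uniformly in $n$ [BL, Section 9]. Let $k$ be an absolute constant, to be determined, and let $\varepsilon=\varepsilon(2N,S^k)$. Take first $n$ and then $\Lambda$ large. Then $(g,\{x,x'\})\mapsto\{gf_n(x),gf_n(x')\}$ carries the transfer of $a$ to an $(\varepsilon/k,S)$-controlled complex $(C,\psi)$ over $P_2\Sigma_n$.

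The length of $C$ depends on $n$, so we cannot yet apply stability. By Ranicki's instant surgery obstruction [Ra, Proposition 4.3], $(C,\psi)$ has the same class as the form
$$\vartheta=\begin{pmatrix}\psi_0&d\\0&0\end{pmatrix}\quad\text{on }C_0^*\oplus C_1,$$
taken modulo the boundaries in the mapping cone of $\varphi$. (That result is stated over rings. We apply it, after an even shift of degrees, to the endomorphism ring of $\bigoplus_i C_i\oplus C_i^*$.)

Up to signs, $\lambda=\vartheta+\vartheta^*$ is the differential of the cone on $C_0^*\oplus C_1$. The cone has a contraction given by a fixed formula in $\varphi$, its inverse and the two homotopies. One component of this contraction gives $\chi$ with $\lambda\chi\lambda=\lambda$. Then $p=\chi\lambda$ is idempotent, and its image is a complement to the boundaries. So our form is $p^*\vartheta p$ on the image of $p$, and its symmetrization has inverse $p\chi p^*$.

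These formulas involve composites of at most $k$ controlled maps, where $k$ does not depend on the length of $C$. We have therefore lifted $a$ to an $(\varepsilon,S^k)$-controlled complex in degree $0$. By stability, $a=0$. ∎

### 6.2. Coherent actions from retractions

The next lemma is the usual lifting argument of Boardman–Vogt [BV], keeping track of the points that occur.

**Lemma 6.2.** *Let $Y$ be a $G$-space and let $H_t$ be a strong deformation retraction onto $X$, with $H_1=\mathrm{id}$. There is a homotopy coherent action on $X$ in which $\Gamma(g_k,\dots,g_0,x)$ is obtained from $x$ by applying $g_0,\dots,g_k$ in order, interspersed with at most $2^{k+1}-1$ maps $H_t$.*

*Proof.* By induction on $k$ we build maps $\Psi(t_{k+1},g_k,t_k,\dots,g_0,x)\in Y$, with $\Psi(x)=x$, and set $\Gamma=\Psi(0,\dots)$. We require that $\Psi(0,\dots)\in X$, that $\Psi(1,g_k,\dots)=g_k\Psi(t_k,\dots)$, and that (a), (b), (c) hold for $i\le k$. Any two of these reductions give the same result in either order.

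If some $g_i=e$, then (c) defines $\Psi$. Otherwise $\Psi$ is prescribed on all faces of the cube of parameters except $t_{k+1}=0$, and it takes values in $X$ on the rim of that face. Extend it using a retraction of the cube onto the prescribed faces.

Now compose with $H_u$, where $u$ is a continuous function off the rim which is $0$ on the free face and $1$ on the other faces. The result is continuous at the rim because $H$ is stationary on $X$. At each stage, the bound on the number of maps $H_t$ is doubled and increased by one. ∎

### 6.3. Spaces of measures

We now construct the spaces $X_n$. Roughly, a point of $X_n$ is a cloud of orbit points, each of which has travelled some way towards $o$, whose present positions are clustered together. The cloud can follow geodesics while its distribution of starting points changes very slowly.

Fix $w=2r+2$. For $n\ge1$, let $\alpha=n^2$, and take $R_0$ and $(U_i)_{i\in I}$ from Proposition 5.1 for $\Omega_{4w,16w\alpha}$. Add to this family the sets $\{(v,g):d(vo,ho)\le21w\}$, indexed by $h\in G$. The result is an $N$-family with $N$ independent of $n$. Put
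$$\eta=1/\max\{R_0,8w,\alpha\},\qquad R=\alpha/\eta,\qquad\beta=R^{-2}.$$
We suppress the dependence on $n$.

For $a\ge0$, let $F^p_ax$ be the point of $c_{x,p}$ at distance $e^{-a}d(x,p)$ from $p$, and let $F_a=F_a^o$. Then $F_aF_b=F_{a+b}$, and (4.1) gives
$$d(F_ax,F_ay)\le(1+a)d(x,y),\qquad d(F^p_ax,F^{p'}_ax)\le3a\,d(p,p').\tag{6.1}$$

Let $Y$ be the space of finitely supported probability measures on $G\times\beta\mathbb N$, topologized as a simplicial complex. The group $G$ acts on the first coordinate, and we call the second coordinate the *age*. Define
$$J(x,\mu)=\int\big(d(x,F_a(vo))+a/\eta\big)\,d\mu(v,a),\qquad L_\varrho(\mu)=\inf_{|x|\le\varrho}J(x,\mu).$$
Let $Q$ be the finite set of $(v,a)$ with $a\le\alpha$ and $|v|\le2Re^\alpha$, and set
$$X=\{\mu\in\operatorname{Prob}(Q):L_R(\mu)\le w\}.$$

Call a sequence $(\mu_n)$ *tame* if $\limsup_nL_{R+K}(\mu_n)\le w$ for some constant $K$. Translation by a fixed $g$ preserves tameness, since (6.1) gives $L_{\varrho+|g|}(g\mu)\le(1+3|g|\eta)L_\varrho(\mu)$.

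**Lemma 6.3.** *The space $X$ is a compact ER. There is a strong deformation retraction $H$ of $Y$ onto $X$ such that, for tame $(\mu_n)$ and any $t_n$, the sequence $H_{t_n}\mu_n$ is tame, and its marginal on $G$ is $o(1)$-close in $\ell^1$ to that of $\mu_n$.*

*Proof.* The retraction has three stages, each stationary on $X$.

*Aging.* Let $A_b$ add $b$ to every age, dividing mass linearly between the two adjacent points of $\beta\mathbb N$. Testing against $F_bx$ and using (6.1), we get
$$L_{e^{-b}\varrho}(A_b\mu)\le(1+b+\beta)L_\varrho(\mu)+\beta\varrho+(b+\beta)/\eta.\tag{6.2}$$
Let $b$ increase from $0$ to $\frac nR\min\{1,\alpha(L_R(\mu)-w)^+\}$. This does not change the marginal, and it preserves tameness by (6.2).

At the end of this stage, a tame sequence has $L_R\le w+o(1)$. Indeed, either $L_R(\mu)\le w+1/\alpha$ to begin with, or $b=n/R$, in which case $e^{-b}(R+K)\le R$ for $n\ge K$.

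*Truncation.* Move the mass outside $Q$ linearly to $(e,0)$. For $|x|\le R$, the integrand of $J$ is at least $R$ outside $Q$ and at most $R$ at $(e,0)$. So $L_R$ does not increase, and the mass moved is at most $L_R(\mu)/R$.

*Renewal.* On the open set $\{L_R>w\}$ of $\operatorname{Prob}(Q)$, put $\tau=(L_R-w)/(L_R-w/2)$. There is a continuous map $x(\mu)$ with $|x(\mu)|\le R$ and $J(x(\mu),\mu)<L_R(\mu)+\tau(\mu)$. To see this, note that a constant map works locally, and that the conditions are convex in $x$. So the local choices can be patched using a partition of unity and geodesic coning.

Let $T(x)$ be the probability measure on $G\times\{0\}$ with weights proportional to $(r-d(x,vo))^+$. Deform $\mu$ through $(1-s)\mu+sT(x(\mu))$ for $0\le s\le\tau$. Along the way, $L_R$ is at most $(1-s)(L_R(\mu)+\tau)+sr$. At $s=\tau$ this is at most $(1-\tau)L_R(\mu)+\tau w/2=w$.

Since $\tau$ tends to $0$ at $X$, this stage extends continuously by the identity on $X$. For tame sequences, $\tau=o(1)$. Finally, this stage retracts a finite simplex onto $X$, so $X$ is an ER. ∎

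*Proof of Theorem 5.* In view of Theorem 4.3, only the Farrell–Jones Conjecture remains. For $i\in I$, let
$$\phi_i(v)=\min\big\{1,\ \alpha^{-1}\inf\{|g|:(v,g)\notin U_i\}\big\},\qquad\Phi(\mu)=\Big(\int\phi_i(v)\,d\mu\Big)_{i\in I}.$$
For each $v$, at most $N$ of the $\phi_i(v)$ are nonzero. So $\Phi$ is an $N$-Lipschitz function of the marginal, with values in $\ell^1(I)$. Moreover $\|\Phi(\mu)\|_1\le N$ and $\|\Phi(g\mu)-g\Phi(\mu)\|_1\le2N|g|/\alpha$.

We claim that for $\mu\in X$, some coordinate of $\Phi(\mu)$ is at least $1/2$. Choose $|x|\le R$ with $J(x,\mu)\le2w$. At least half of the mass lies on pairs $(v,a)$ with $d(x,F_a(vo))\le4w$ and $a\le4w\eta$. For these pairs,
$$d(vo,F_a(vo))\le8w\eta(|x|+4w).$$
If $|x|\le1/\eta$, all these $vo$ are within $20w$ of $x$, and we use one of the added sets. If $|x|\ge1/\eta$, then $|x|\ge R_0$, and $(v,g)\in\Omega_{4w,16w\alpha}(x,o)$ whenever $|g|\le\alpha$. In both cases a single $\phi_i$ equals $1$ on all these $v$, proving the claim.

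Let $f(\mu)$ be the normalization of $(\Phi(\mu)-1/4)^+$. It has at most $4N$ nonzero coordinates, and it is a uniformly Lipschitz function of $\Phi(\mu)$. So $f$ maps $X$ to the $4N$-skeleton of the simplex on $I$, which we barycentrically subdivide to obtain $\Sigma$. Its stabilizers lie in $\mathcal F$.

Let $\Gamma$ come from Lemmas 6.2 and 6.3. For fixed $g_0,\dots,g_k$, its values are reached from $X$ by boundedly many translations and maps $H_t$. These preserve tameness. Up to $o(1)$, the translations commute with $\Phi$ and the maps $H_t$ preserve $\Phi$. Hence Proposition 6.1 applies.

Groups in $\mathcal F$ satisfy the conjecture, so the transitivity principle lets us pass from $\mathcal F$ to the virtually cyclic subgroups; see [BFL] for both facts. Finally, for $F$ finite, $G\wr F$ acts on the $\ell^1$ product $M^F$ as in Theorem 5, so the same argument applies to it. ∎

## 7. Stabilizing the distance formula

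We now return to the HHS $(\mathcal X,\mathfrak S)$ and begin the proof of Theorem 2.1. The main result of this section is Proposition 7.3, which says that a smoothed vector of projection distances is additive up to bounded $\ell^1$ error.

### 7.1. Counting domains

Call $U$ *relevant* for $x,y$ if $d_U(x,y)>10E$.

**Lemma 7.1.** *Let $x,y\in\mathcal X$.*

1. *For $r\ge1$, there are $O(r^\xi)$ relevant $U$ such that $\min\{d_W(x,U),d_W(y,U)\}\le r$ for all $W\sqsupsetneq U$.*
2. *Each domain $V$ is nested in $O(1)$ relevant domains.*

*Proof.* (1) It suffices to show that, for each $W$, the domains $U\sqsubsetneq W$ being counted are nested in $O(r)$ domains properly nested in $W$. We can then iterate, starting from the maximal domain.

If $d_W(x,y)\le2r+20E$, this is (H6). Otherwise take $x',y'$ on a hierarchy path with $d_W(x,x')$ and $d_W(y,y')$ in $[r+5E,r+6E]$. By (H1) we have $(x'|y')^W_U>E$, so $d_U(x',y')\le E$. Hence $d_U(x,x')>E$ or $d_U(y,y')>E$, and (H6) applies to these two pairs.

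(2) Divide the relevant $U\sqsupsetneq V$ into two classes, according to whether $d_U(x,V)\le2E$. By (2.1) and (H4), transverse domains fall in different classes. Now use (H5). ∎

### 7.2. Smoothed distances

Put $q_U(x,y)=\sup_{W\sqsupsetneq U}(x|y)^W_U$, with $q_U=0$ if $U$ is maximal. By (H3), $q_U(x,y)>E$ implies $d_U(x,y)\le E$. The next lemma turns this bounded error into an exponentially small one.

**Lemma 7.2.** *There are symmetric functions $D_U$ on $\mathcal X^2$, natural under automorphisms, such that $d_U-2E\le D_U\le d_U$ and*
$$|D_U(x,y)-D_U(z,y)|\le32E\cdot2^{-q_U(x,z)/2E}\quad\text{whenever }q_U(x,z)\ge8E.$$

*Proof.* We claim that $q_U(x,z)\ge\min\{q_U(x,y),q_U(y,z)\}-2E$. Suppose that $(x|y)^W_U$ and $(y|z)^{W'}_U$ are both at least $t>2E$. The domains $W,W'$ are not orthogonal, as both contain $U$. They are not transverse, as (H4) would then make both $d_W(y,W')$ and $d_{W'}(y,W)$ exceed $E$.

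If $W=W'$, we use (H1). If, say, $W'\sqsubsetneq W$, then $(x|y)^W_{W'}>E$ by (H4). So $d_{W'}(x,y)\le E$, and $(x|z)^{W'}_U\ge t-E$. This proves the claim.

By Frink's lemma [Fr], the largest pseudometric $\delta_U\le2^{-q_U/2E}$ is at least $\frac14\,2^{-q_U/2E}$ on distinct points. In particular, $\delta_U\le1/8$ implies $d_U\le E$. Define
$$D_U(x,y)=\inf\big\{d_U(x',y')+32E(\delta_U(x,x')+\delta_U(y,y')):\ \delta_U(x,x'),\delta_U(y,y')\le\tfrac18\big\}.$$
The bounds on $D_U$ follow.

Competitors with $\delta_U(x,x')\ge1/16$ have value at least $d_U(x,y)$, so they can be discarded. If $\delta_U(x,z)\le1/16$, the remaining ones are competitors for $(z,y)$. Hence $D_U(z,y)\le D_U(x,y)+32E\delta_U(x,z)$, and symmetrically. ∎

Set $K=100E_1$, where $E_1\ge10E$ is a constant depending only on $E$, specified in Section 9. Define
$$a_U(x,y)=(D_U(x,y)-K)^+,\qquad a(x,y)=(a_U(x,y))_U.$$

**Proposition 7.3.** *If $m$ is $B$-between $x$ and $y$, then $\|a(x,y)-a(x,m)-a(m,y)\|_1=O_B(1)$.*

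*Proof.* Each coordinate is $O_B(1)$. A nonzero coordinate $U$ is relevant for $x,m$ or for $m,y$, and by symmetry we consider the former. Put $r(U)=\sup_{W\sqsupsetneq U}d_W(m,U)$.

For $W\sqsupsetneq U$ we have $(x|m)^W_U\le E$ and $(x|y)^W_m\le B$. The triangle inequality then gives $(m|y)^W_U\ge d_W(m,U)-E-B$. So $q_U(m,y)\ge r(U)-E-B$.

If $r(U)\ge9E+B$, then $a_U(m,y)=0$, and by Lemma 7.2 the coordinate is $O_B(2^{-r(U)/2E})$. By Lemma 7.1(1), only $O(r^\xi)$ of these domains have $r(U)\le r$. The sum is therefore bounded. ∎

### 7.3. The metric

Let $H$ be a set with a symmetric irreflexive relation $\perp$. A *clique* is a pairwise orthogonal subset. A function $w:H\to[0,\infty)$ is *admissible* if its $\ell^2$ norm $|w|_A$ is at most $1$ on every clique $A$. For finitely supported $b$, put
$$\|b\|=\sup_{w\text{ admissible}}\sum_hw_h|b_h|.$$
This is a monotone norm, and on $\mathfrak S$ it is equivalent to $\|\cdot\|_1$ by (H5).

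We will split domains into *pieces*, declaring two pieces orthogonal when their domains are. The norm of a nonnegative vector on pieces is unchanged by summing over the pieces of each domain.

Applying Proposition 7.3 at a median of $x,y,z$ gives $\|a(x,y)\|\le\|a(x,z)\|+\|a(z,y)\|+C_0$ for some $C_0>0$. Hence
$$d_2(x,y)=\|a(x,y)\|+C_0\qquad(x\ne y)$$
defines an invariant metric. It is quasi-isometric to $d$ by (H7).

## 8. Rough geodesics

In this section we prove Theorem 2.1(1). We write $a(x,y)$ as an efficient sum of vectors supported on cliques, and arrange these in an order which a hierarchy path can follow.

### 8.1. A scheduling lemma

Let $(H,\perp)$ be finite. Let $p:H\to\mathbb R$ be a function, and let $\ll$ be a relation between distinct non-orthogonal elements. For cliques $A,B$, consider the bipartite graph joining non-orthogonal elements of $A-B$ and $B-A$. We assume:

$(*)$ If a component of this graph has an edge $k\ll h$ with $h\in A$ and $k\in B$, then on every edge of that component, $p$ is smaller at the endpoint in $B$.

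**Lemma 8.1.** *For every $b\ge0$ there is a coordinatewise non-decreasing, piecewise linear path $\sigma:[0,\|b\|]\to\mathbb R^H$ from $0$ to $b$ with the following properties. Its velocities are Euclidean unit vectors supported on cliques. If $h\ll k$, then $\sigma_h$ reaches $b_h$ before $\sigma_k$ becomes positive.*

Such velocities have norm at most $1$, so $\|\sigma(t)-\sigma(s)\|=|t-s|$.

*Proof.* Let $w$ realize $\|b\|$. Lagrange duality gives $b=\sum_A\lambda_A\,w1_A$ with $\lambda_A\ge0$, summed over the cliques on which $w>0$ and $|w|_A=1$. Pairing with $w$ gives $\sum\lambda_A=\|b\|$.

Regard $u=w^2$ as a measure, and put $P(A)=\int_Ap\,du$. Among all such decompositions, choose one maximizing $\sum\lambda_AP(A)^2$. Traverse its cliques in order of increasing $P$.

Suppose that the conclusion fails. Then two cliques in use have $P(A)\le P(B)$ and contain $h\in A$ and $k\in B$ with $k\ll h$. Let $A_0\sqcup B_0$ be the component of this edge. Exchanging $A_0$ and $B_0$ gives cliques $A',B'$ of total mass $2$. So each has mass $1$, and $u(A_0)=u(B_0)$.

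By $(*)$, for every $t$ the set
$$(A-A_0)\cup(A_0\cap\{p\le t\})\cup(B_0\cap\{p\ge t\})$$
is a clique. Hence $u(B_0\cap\{p\ge t\})\le u(A_0\cap\{p>t\})$, with strict inequality for $t$ slightly above $\max_{B_0}p$. Integrating, we get $P(A')<P(A)$, while $P(A')+P(B')=P(A)+P(B)$. Moving weight from $A,B$ to $A',B'$ now increases $\sum\lambda_AP(A)^2$, a contradiction. ∎

### 8.2. Proof of Theorem 2.1(1)

Fix $x,y$, and abbreviate $a_U=a_U(x,y)$ and $d_U=d_U(x,y)$. Split each positive $a_U$ into $\lceil a_U\rceil$ equal pieces. We label these $(U,s)$, where $s=K/2+ka_U/\lceil a_U\rceil$ for $1\le k\le\lceil a_U\rceil$. Thus $K/2\le s\le d_U-K/2$.

*Ordering the pieces.* Take a hierarchy path $(x_i)$ from $x$ to $y$. Let $p(U,s)=i+s/(1+d_U)$, where $i$ is the first index with $d_U(x,x_i)\ge s$. If $h=(U,s)$ and $k=(V,s')$, with $\rho^V_U$ defined, then
$$s<d_U(x,V)-10E\Rightarrow p(h)<p(k),\qquad s>d_U(x,V)+10E\Rightarrow p(k)<p(h).\tag{8.1}$$
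Indeed, (H3) gives $d_V(x,x_j)\le E$ for all $j\le i$ in the first case, and $d_V(x_{i-1},y)\le E$ in the second.

Declare $h\ll k$, respectively $k\ll h$, when the hypotheses in (8.1) hold with $11E$ in place of $10E$. Order the pieces of a single domain by $s$. By (2.1), pieces of transverse domains are always related.

We check $(*)$. Suppose that $h=(U,s)$ has at least two neighbors. Their domains are pairwise orthogonal, and none is orthogonal to $U$, so $U$ is nested in none of them. Hence their projections to $\mathcal C(U)$ are defined, and these are $E$-close by (H4). So if one edge at $h$ is related by $\ll$, then (8.1) shows that $p$ orients all edges at $h$ in the same way.

It also follows that an edge whose endpoints both have at least two neighbors joins transverse domains, and is therefore related by $\ll$. The orientation thus propagates through the component, which proves $(*)$.

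*Realizing the schedule.* Take $\sigma$ from Lemma 8.1 and sum over the pieces of each domain. Put $s_U(t)=K/2+\sigma_U(t)$ if $a_U>0$, and $s_U(t)=0$ otherwise. If $a_U,a_V>0$ and $\rho^V_U$ is defined, then the schedule gives
$$s_U(t)<d_U(x,V)-K\Rightarrow\sigma_V(t)=0,\qquad s_U(t)>d_U(x,V)+K\Rightarrow\sigma_V(t)=a_V.\tag{8.2}$$
In the first case, the first unfinished piece of $U$ precedes all pieces of $V$. Such a piece exists because $d_U(x,V)\le d_U+2E$. In the second case, the last finished piece of $U$ follows all pieces of $V$.

For each $U$, take the point at distance $s_U(t)$ along a geodesic from $x$ to $y$ in $\mathcal C(U)$. This tuple is $O(1)$-consistent. For pairs with $a_U,a_V>0$, this follows from (8.2), (2.1) and the bounded geodesic image axiom. For other pairs, one of the two geodesics has bounded length, and consistency is inherited from $x$ and $y$.

The realization theorem gives a point $\gamma(t)$ whose projections are $O(1)$-close to the tuple, and we take $x,y$ as endpoints. Since each $s_U$ is monotone, the betweenness statement holds.

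*Estimating distances.* Let $m=\gamma(t)$. We claim that $\|a(x,m)-\sigma(t)\|_1=O(1)$. Each coordinate is $O(1)$.

Fix a large constant $r_0$. By Lemma 7.1(1), all but $O(1)$ of the domains $U$ with $a_U>0$ have $d_W(m,U)>r_0$ for some $W\sqsupsetneq U$. Both $m$ and $U$ lie near the geodesic in $\mathcal C(W)$, so $a_W>0$ and $|s_W(t)-d_W(x,U)|\ge r_0-O(1)$. By (8.2) and (H3), either $\sigma_U(t)=0=a_U(x,m)$, or $\sigma_U(t)=a_U$ and $a_U(m,y)=0$. In both cases, and also when $a_U=0$, we have
$$|a_U(x,m)-\sigma_U(t)|\le|a_U(x,y)-a_U(x,m)-a_U(m,y)|.$$
The claim now follows from Proposition 7.3.

Using that proposition again, $d_2(\gamma(s),\gamma(t))=\|\sigma(t)-\sigma(s)\|+O(1)=|t-s|+O(1)$. Finally, we extend $\gamma$ by a constant path to the interval $[0,d_2(x,y)]$. ∎

## 9. Cubical models for four points

In this section we prove Theorem 2.1(2). As in [BHS21], we use walls pulled back from the hyperbolic spaces. A wall in $\mathcal C(U)$ behaves badly near the projection of a relevant $V\sqsubsetneq U$, and the main work is to redistribute weights so as to avoid this.

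### 9.1. Legs and pieces

After moving $m$ a bounded distance, we assume that it is $E$-between $x$ and $y$. Let $c,m_x,m_y$ be medians of $(x,y,z)$, $(x,m,z)$ and $(y,m,z)$.

In each $\mathcal C(U)$, up to an error depending only on $E$, we see a tripod with feet $x,y,z$ and center $c$, with $m\in[x,y]$. Here $m_x$ is whichever of $m,c$ is nearer to $x$, and $m_y$ is the other. We define five *legs* $(p_i,q_i)$, each separating a subset of $\{x,y,z,m\}$ from its complement.

| $i$ | 1 | 2 | 3 | 4 | 5 |
|---|---|---|---|---|---|
| $(p_i,q_i)$ | $(x,m_x)$ | $(y,m_y)$ | $(z,c)$ | $(m,m_y)$ | $(m,m_x)$ |
| subset | $\{x\}$ | $\{y\}$ | $\{z\}$ | $\{x,m\}$ | $\{y,m\}$ |

Put $a^i=a(p_i,q_i)$, and write $\approx$ for equality up to $O(1)$ in $\ell^1$. Proposition 7.3 gives
$$a^5+a(m_x,c)\approx a(m,c)\approx a^4+a(m_y,c),\qquad a^4+a^5\approx a(m_x,m_y)\approx a(m_x,c)+a(m_y,c).$$
Hence $a(m_x,c)\approx a^4$ and $a(m_y,c)\approx a^5$. It follows that, for $u,v\in\{x,y,z,m\}$,
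$$a(u,v)\approx\sum_{i\text{ separating }u,v}a^i.\tag{9.1}$$
Only legs $4$ and $5$ separate both diagonals $(x,y)$ and $(z,m)$. In particular,
$$\Delta:=1+\|a^4\|_1+\|a^5\|_1=O(1+\min\{d_2(x,y),d_2(z,m)\}).$$

A *piece* is now a pair $h=(U,i)$ with $a^i_U>0$, and its initial weight is $b_h=a^i_U$. Put $\ell_h=d_U(p_i,q_i)>K$ and $\tau_h=(\,\cdot\,|q_i)^U_{p_i}\in[0,\ell_h]$. By tree approximation there is $E_1\ge10E$, depending only on $E$, such that:

- $\tau_h$ sends $x,y,z,m$ within $E_1$ of the two ends of $[0,\ell_h]$, according to the partition of leg $i$;
- if $j\ne i$ and $(p_j|q_j)^U_s\le E$, then $\tau_h(s)$ is within $E_1$ of an end;
- for two pieces with the same domain, the partitions defined by $\tau_h>\ell_h/2$ do not cross.

For a piece $k=(V,j)$ with $\rho^V_U$ defined, write $\tau_h(k)=\tau_h(\rho^V_U)$. We say that $k$ is *inside* $h$ if $\tau_h(k)\in[2E_1,\ell_h-2E_1]$. In that case $j=i$ by (H3), and $V\sqsubsetneq U$ by (2.1). So everything orthogonal to $h$ is orthogonal to $k$. Conversely, (H4) gives:

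$(\dagger)$ If $\tau_h(k)\in[3E_1,\ell_h-3E_1]$ and $k'\perp k$, then either $k'\perp h$, or $k'$ is inside $h$ and $|\tau_h(k)-\tau_h(k')|\le E$.

Say that $k$ *obstructs* $h$ if both have positive weight and $|\tau_h(k)-\ell_h/2|\le2E_1$. Let $N_b(u,v)$ be the norm of the restriction of $b$ to the legs separating $u,v$. By (9.1), initially $N_b=d_2+O(1)$.

### 9.2. Removing obstructions

**Lemma 9.1.** *We can change the weights in legs $4$ and $5$ so that none of their pieces is obstructed, changing each $N_b(u,v)$ by $O(\Delta^\theta)$.*

*Proof.* Put $n=1+\lceil\Delta^{1/(\xi+2)}\rceil$, and call $h$ *long* if $\ell_h>10nE_1$. Process all pieces of these legs, treating each domain before those nested in it. If $h$ is not long, set its weight to $0$.

If $h$ is long, divide $[3E_1,3E_1+2nE)$ into $n$ windows of length $2E$. Choose the window carrying the least weight, and set the weights of the pieces with $\tau_h$-value in it to $0$. Do the same at the other end. Let $H_h$ consist of $h$ and the pieces between the two chosen windows.

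By $(\dagger)$, any other piece of positive weight is orthogonal to all of $H_h$ or to none of it. So an admissible function on $H_h$ interacts with those pieces only through its largest $\ell^2$ norm on a clique. We can therefore give $h$ the weight $\|b1_{H_h}\|$, and the rest of $H_h$ the weight $0$, without changing any $N_b(u,v)$.

This clears the middle of $h$. A piece $k$ there cannot regain weight later, because by (H4) the pieces inside $k$ have been cleared too.

It remains to bound the discarded weight. The windows of $h$ cost at most $2/n$ times the initial weight inside $h$. By Lemma 7.1(2), these costs sum to $O(\Delta/n)$.

Now suppose that a piece $(U,i)$ which is not long has positive weight when it is processed. Then $\rho^U_W$ is $O(n)$-close to $p_i$ or $q_i$ for every $W\sqsupsetneq U$, as otherwise $(W,i)$ would have cleared it. By Lemma 7.1(1) there are $O(n^\xi)$ such pieces, each of weight $O(n)$. The total is $O(\Delta/n+n^{\xi+1})=O(\Delta^\theta)$. ∎

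The other legs may be far longer than $\Delta$, so we cannot afford to discard weight there. However, each of them separates only one diagonal.

**Lemma 9.2.** *We can change the weights in legs $1,2,3$ so that none of their pieces is obstructed, without increasing any $N_b(u,v)$ and without changing $N_b(x,y)$ or $N_b(z,m)$.*

*Proof.* We ignore pieces of weight $0$. Suppose that $k$ obstructs $h$, and let $w$ realize $N_b$ for the diagonal separated by their leg.

If necessary, increase $w_k$ until some clique $A\ni k$ of pieces inside $h$ has $|w|_A\ge w_h$. This keeps $w$ admissible. Indeed, by $(\dagger)$, a clique containing $k$ consists of a part inside $h$ and a part orthogonal to $h$, and $w^2$ has mass at most $1-w_h^2$ on the latter.

Choose a nonnegative Euclidean unit vector $\nu$ on $A$ with $\langle w,\nu\rangle\ge w_h$, and replace $b_h1_h$ by $b_h\nu$. Pairing with $w$ shows that the norm of this diagonal does not decrease. The other diagonal is unaffected.

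No norm increases, since any admissible $w'$ stays admissible when $w'_h$ is replaced by $|w'|_A$. The support of $b$ has shrunk, so repeating this step terminates. ∎

### 9.3. Proof of Theorem 2.1(2)

Apply both lemmas. To each piece $h$ of positive weight, associate the wall of $\mathcal X$ with half-space $h^+=\{v:\tau_h(v)>\ell_h/2\}$. It separates $x,y,z,m$ as its leg does. We claim that two walls cross exactly when their pieces are orthogonal.

Orthogonal pieces cross by (H9), and pieces of the same domain do not cross. In the remaining case, say $h=(U,i)$ and $k=(V,j)$ with $s=\rho^V_U$ defined. Since $k$ does not obstruct $h$, we may assume by symmetry that $\tau_h(s)<\ell_h/2-2E_1$. For $v,v'\in h^+$, (H1) gives $(v|v')_{p_i}\ge\ell_h/2-E$ and $(s|v)_{p_i}\le\tau_h(s)+E$. Hence
$$(v|v')_s\ge(v|v')_{p_i}-(s|v)_{p_i}>E.$$
By (H3), all of $h^+$ projects $E$-close to $q_i$ in $\mathcal C(V)$. As $\tau_k(q_i)$ is within $E_1$ of an end, $h^+$ lies on one side of the wall of $k$. This proves the claim.

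Let $\mathcal Q$ be the dual cube complex, in which edges dual to $h$ have length $b_h$. Repeated walls, if any, are merged and their weights added. With Euclidean boxes as cells, $\mathcal Q$ is CAT(0). The points $x,y,z,m$ determine vertices, and we claim that $d(\hat u,\hat v)=N_b(u,v)$; compare [AOS].

If $w$ is admissible, then the $w$-weighted sum of the coordinates across the hyperplanes separating $\hat u,\hat v$ is $1$-Lipschitz on each cell. This gives $d(\hat u,\hat v)\ge N_b(u,v)$.

Conversely, order these hyperplanes by separation from $\hat u$, and let $p$ be a linear extension. Condition $(*)$ holds by transitivity. Lemma 8.1 then gives the coordinates of a path in $\mathcal Q$ from $\hat u$ to $\hat v$ of length $N_b(u,v)$.

The required inequalities now follow from (9.1) and Lemmas 9.1 and 9.2. ∎
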